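\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}

\title{Decoding Implicit Moment Tensors\\
and Learning Mixtures with Unknown Noise Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

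\begin{document}
\maketitle

\begin{abstract}
We consider the problem of learning a $k$-component mixture on $\R^d$ in time polynomial in $d$, $k$ and the inverse accuracy. Diakonikolas and Kane showed how to estimate inner products with a high-order moment tensor $\sum_{i\le k} w_i v_i^{\otimes m}$ without writing it down. We strengthen their result in two ways. First, the rank bound is unnecessary: the moments of any probability measure on the unit ball can be estimated implicitly, at a cost independent of $k$. Second, the implicit description can be \emph{decoded}: moments of logarithmic order give, in polynomial time, a list that approximates every heavy atom to any constant accuracy. Using these tools, we obtain what are to our knowledge the first fully polynomial-time algorithms for the following models.
\begin{itemize}[leftmargin=*]
\item {\bf Mixtures of Linear Regressions.} Under Gaussian covariates, we learn any $k$-mixture to total variation distance $\eps$ in $\poly(d,k,1/\eps)$ time. The regressors and weights are arbitrary, and each component has its own unknown noise level. The previous bounds were quasi-polynomial in $k$ or exponential in the inverse noise variance. Without noise, we recover all regressors exactly in $\poly(d,1/w_{\min})$ time, with no separation assumption.
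\item {\bf Mixtures of Spherical Gaussians.} We learn any mixture $\sum_{i\le k}w_iN(\mu_i,\sigma_i^2I)$ to total variation distance $\eps$ in $\poly(d,k,1/\eps)$ time. Such a bound was known only when all the variances are equal.
\end{itemize}
\end{abstract}

\section{Introduction}\label{sec:intro}

Mixture models in high dimensions can often be learned from few samples long before anyone knows how to learn them quickly. When the number of components $k$ grows along with the dimension $d$, moment methods typically need tensors of order about $\log k$, and forming them takes quasi-polynomial time. For Gaussians with general covariances, there is evidence that super-polynomial time is unavoidable~\cite{DKS17}. For more structured models, Liu and Li~\cite{LL22} and Diakonikolas and Kane~\cite{DK24} showed that the tensors can be handled implicitly.

The density estimators of~\cite{DK24} expand the target around one fixed Gaussian, and are efficient only when every component is fairly close to it. This excludes regressions with small noise, and Gaussians that lie far apart or have different variances. \emph{We show how to turn an implicit moment tensor into explicit estimates of its components (Theorem~\ref{thm:main-inf}), and use these estimates to move the point of expansion to each component in turn. This removes all three restrictions.}

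Throughout, running times count operations on real numbers, and ``with high probability'' means with probability at least $9/10$. We begin with the consequences for learning.

\subsection{Efficiently Learning Mixture Models}

\paragraph{Mixtures of Linear Regressions}
Let $L_{\beta,\sigma}$ be the law of $(x,y)$, where $x\sim N(0,I_d)$, $y=\beta\cdot x+\sigma\xi$, and $\xi\sim N(0,1)$ is independent of $x$. A $k$-mixture of linear regressions ($k$-MLR) is a distribution $\sum_{i=1}^k w_iL_{\beta_i,\sigma_i}$.

For a common noise level $\sigma\le 1$ and $\|\beta_i\|\le1$, the density estimator of~\cite{DK24} runs in time $\poly(d,k)(1/\eps)^{O(1/\sigma^2)}$. That paper asks whether the dependence on $\sigma$ can be removed, and whether the parameters can be estimated in polynomial time. We answer both questions.

\begin{theorem}[Density Estimation for $k$-MLR]\label{thm:mlr-dens}
There is an algorithm that, given $k$, $\eps$ and sample access to a $k$-MLR $F$ with arbitrary unknown $w_i$, $\beta_i$ and $\sigma_i>0$, uses $\poly(d,k,1/\eps)$ samples and time, and with high probability outputs a sampler for a distribution $H$ with $\dtv(H,F)\le\eps$.
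\end{theorem}

The bound has no dependence, not even a logarithmic one, on the sizes of the $\beta_i$ and $\sigma_i$. For parameter estimation, the mixture need not even be finite.

\begin{theorem}[Parameter Estimation for MLR]\label{thm:mlr-par}
Let $F=\int L_{\beta,\sigma}\,d\pi(\beta,\sigma)$, where $\pi$ is any probability measure on $\R^d\times[0,\infty)$. There is an algorithm that, given $w>0$, uses $\poly(d,1/w)$ samples and time and outputs a list of vectors. With high probability, for every atom $(\beta,\sigma)$ of $\pi$ of mass at least $w$, the list contains a vector within distance $36\sigma$ of $\beta$. Moreover, the list has at most $k$ elements if $\pi$ is supported on $k$ points.
\end{theorem}

In particular, the regressors of a noiseless $k$-MLR are recovered \emph{exactly} in $\poly(d,1/w_{\min})$ time. With noise, a separation of $200\max_i\sigma_i$ suffices to reach any accuracy in polynomial time (Corollary~\ref{cor:sep}). The best previous parameter estimation algorithm was quasi-polynomial in $k$, even for separated regressors and no noise~\cite{DK20}.

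\paragraph{Mixtures of Spherical Gaussians}
A $k$-mixture of spherical Gaussians has the form $\sum_{i=1}^kw_iN(\mu_i,\sigma_i^2I)$. Polynomial-time density estimation was obtained in~\cite{DK24} for $\sigma_i=1$ and $\|\mu_i\|=O(\sqrt{\log k})$. Do and Dao~\cite{DD26} recently removed the condition on the means. Their algorithm needs all components to share one variance, which may be unknown. We treat the whole class.

\begin{theorem}[Density Estimation for Spherical Gaussian Mixtures]\label{thm:gmm}
There is an algorithm that, given $k$, $\eps$ and sample access to $F=\sum_{i=1}^kw_iN(\mu_i,\sigma_i^2I)$ with arbitrary unknown $w_i$, $\mu_i$ and $\sigma_i>0$, uses $\poly(d,k,1/\eps)$ samples and time, and with high probability outputs a sampler for a distribution $H$ with $\dtv(H,F)\le\eps$.
\end{theorem}

For unequal variances, and without separation or non-degeneracy assumptions, the earlier algorithms we know of are polynomial only for fixed $k$.

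\subsection{Main Result: Estimating and Decoding Implicit Moment Tensors}

The following is an informal version of Theorem~\ref{thm:main}.

\begin{theorem}[Informal]\label{thm:main-inf}
Let $Q$ be any probability measure on the unit ball of $\R^d$, and let $M_t=\int v^{\otimes t}dQ(v)$. Suppose that for $t=m$ and for all even $t\le2m$ we have a suitably structured unbiased estimator of $M_t$ with variance at most $V$ in every direction.
\begin{enumerate}[label=(\alph*),leftmargin=*,nosep]
\item In time $\poly(d,m,V,1/\delta)$ we can compute a succinct description of a tensor within Euclidean distance $\delta$ of $M_m$.
\item For every constant $\gamma>0$, in time $\poly(d,V,2^m)$ we can compute a list that contains a point within distance $\gamma$ of every atom of $Q$ of mass at least $e^{-2m}$.
\end{enumerate}
\end{theorem}

\paragraph{Comparison to Prior Work}
The main result of~\cite{DK24} (Proposition 3.2 there) corresponds to part (a) for measures with $k$ atoms, at a cost polynomial in $k$. It answers inner product queries and does not locate the atoms. Recent works locate directions from implicit moments in particular models: sums of $k$ ReLUs~\cite{DDWZ26}, and self-selection with separated regressors~\cite{Zho26}. Part (b) needs neither finite support nor separation. Furthermore, its decoding step (Proposition~\ref{prop:decode}) uses only a subspace of dimension $2^{O(m)}$ that nearly contains $v^{\otimes m}$. The rest of that subspace may be arbitrary, and the constant in the exponent may be large. We need this generality for Theorem~\ref{thm:gmm}, where we have no unbiased estimator of $\sum_iw_i\mu_i^{\otimes m}$.

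\subsection{Technical Overview}

\subsubsection{Proof Overview of Theorem~\ref{thm:main-inf}}
We use the recursive projections of~\cite{LL22,DK24}, which add one tensor factor at a time and then compress. In place of the top $k$ eigenvectors, we keep those whose eigenvalue exceeds a threshold. A trace bound limits their number. What we discard may have large trace, but it has small operator norm, and we show that only the operator norm affects $M_m$.

To decode a subspace $U$, we take a random tensor in $U$ and contract all but one of its factors with Gaussian vectors. Suppose that $u^{\otimes m}$ is close to $U$, and imagine shifting these vectors towards $u$, one after another. The expected squared size of the contraction must eventually grow exponentially, so some single shift doubles it. Leaving that factor free gives a vector with constant correlation with $u$. Dispensing with the shifts costs a factor $2^{O(m)}$ in probability. We then project out the vector found and repeat a constant number of times.

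\subsubsection{From Theorem~\ref{thm:main-inf} to Learning Mixtures}
Both algorithms keep a short list of centers. They decode around each center to get a longer and more accurate list, and then prune it. At the end, the implicit moments around the centers give a space of polynomial dimension that nearly contains the \emph{square root} of each heavy component density. One convex likelihood maximization then fits the mixture.

\paragraph{Spherical Gaussians}
Adding and subtracting a Gaussian vector splits a sample into two views. With a common variance, the views can be made independent given the component, and their cross-moment matrices have rank $k$. With unequal variances the views are correlated, in some components negatively. We use inner products between samples to remove the components whose variance is far from that of the target. The remaining correlations are small and nonnegative, and Mehler's formula then bounds the number of large eigenvalues. The argument treats one component at a time and assumes nothing about the others. Thus light components never have to be located, which is the main obstacle addressed in~\cite{DD26}. We obtain starting points by revealing the coordinates one by one.

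\paragraph{Linear Regressions}
Weighting a sample by $e^{\ii\omega(y-b\cdot x)}$ gives the moments of the vectors $\beta-b$, with positive weights that decay rapidly away from $b$. The variance does not depend on $b$ or $\omega$, so each round of decoding halves the distance to a regressor until it reaches the noise level. To make the number of rounds independent of scale, we skip any long range of distances that carries little mass by solving a linear system on samples with small residuals.

\subsection{Prior and Related Work}

\paragraph{Learning Mixtures of Linear Regressions}
The dependence on $k$ was exponential in~\cite{LL18}, $\exp(\tilde O(\sqrt k))$ in~\cite{CLS20}, and quasi-polynomial in~\cite{DK20}. Using the Fourier transform of the residual to detect the nearest regressor is an idea of Chen, Li and Song~\cite{CLS20}. Our loop of decoding, testing and pruning follows the scheme by which Diakonikolas, Diakonikolas, Wang and Zarifis~\cite{DDWZ26} learn positive sums of ReLUs in fully polynomial time; see also Zheng~\cite{Zhe26}.

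\paragraph{Learning Mixtures of Spherical Gaussians}
Unequal variances can be handled for fixed $k$~\cite{MV10,DKK16,BDJ22}, under separation~\cite{AK01,DKS18}, or for linearly independent means~\cite{HK13}. Splitting a sample into two views is known as data fission~\cite{LDWR23}. Do and Dao~\cite{DD26} combine it with a cover of the means and local implicit moments. Gatmiry, Kelner and Lee~\cite{GKL25} maintain approximate centers along a sequence of noise levels, as we do along the coordinates. We also borrow distance concentration from~\cite{AK01}, spectral filtering from~\cite{DKK16}, and list reduction from~\cite{DKS18}.

\paragraph{Tensor Methods}
Isolating a component with logarithmically many random linear forms goes back at least to Barak, Kelner and Steurer~\cite{BKS15}, and random contractions also drive~\cite{DDWZ26}. Covers of $\{v: v^{\otimes m}\text{ is near }U\}$ were introduced in~\cite{DK20}. For $\dim U=2^{\Theta(m)}$ and constant radius, the covers there have size $2^{O(m^3)}$, while Proposition~\ref{prop:decode} gives size $2^{O(m)}$.

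\subsection{Organization}
Section~\ref{sec:prelims} collects standard facts. Section~\ref{sec:main} proves the main result, and Section~\ref{sec:apps} proves Theorems~\ref{thm:mlr-dens}--\ref{thm:gmm}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation}
We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|_{\rm op}$ for the operator norm, and $\ii$ for $\sqrt{-1}$. Real linear maps are extended linearly to complex tensors. We assume $\eps,w\le 1/2$. Algorithms may evaluate elementary functions, draw Gaussians, and compute eigendecompositions exactly. Every step uses fresh samples. A subroutine that exceeds its stated time or size bound is stopped and returns a trivial output.

\paragraph{Hermite Analysis}
Let $h_t$ be the orthonormal Hermite polynomials for $N(0,1)$. The Hermite tensor is $H_t(x)=\E_{z\sim N(0,I)}[(x+\ii z)^{\otimes t}]/\sqrt{t!}$. We follow~\cite{DK24} in using this formula as an estimator.

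\begin{fact}\label{fact:gauss}
Let $x,z\sim N(0,I_d)$ be independent, and let $T$ be a real tensor of order $t$.
\begin{enumerate}[label=(\roman*),leftmargin=*,nosep]
\item $\langle u^{\otimes t},H_t(x)\rangle=h_t(u\cdot x)$ for unit $u$. Also $\E\langle T,H_t(x)\rangle^2\le\|T\|^2$, and Hermite tensors of different orders are orthogonal.
\item $\E[(\mu+x+\ii z)^{\otimes t}]=\mu^{\otimes t}$ and $\E|\langle T,(x+\ii z)^{\otimes t}\rangle|^2\le2^tt!\,\|T\|^2$.
\item (Hypercontractivity) If $p$ has degree at most $t$, then $\E[p(x)^4]\le9^t\,\E[p(x)^2]^2$.
\item (Shift) For every function $f$, $|\E f(x+\mu)|\le e^{\|\mu\|^2/2}\,\E[f(x)^2]^{1/2}$.
\item (Mehler) Let $x'=\varrho x+\sqrt{1-\varrho^2}z$. If $f$ is vector-valued with Hermite coefficients $c_\alpha$, $\alpha\in\mathbb N^d$, then $\E[f(x)f(x')^\top]=\sum_\alpha\varrho^{|\alpha|}c_\alpha c_\alpha^\top$.
\item For $0<\theta\le1$, $\Pr[\,|\|x\|^2-d|>\theta d\,]\le2e^{-\theta^2d/8}$. Also $\dtv(N(\mu,I),N(\mu,\sigma^2I))=O(\sqrt d\,|\sigma-1|)$.
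\end{enumerate}
\end{fact}

\section{Main Result: Proof of Theorem~\ref{thm:main-inf}}\label{sec:main}

\subsection{Formal Framework and Statement of Main Result}

We represent subspaces of tensors as in~\cite{LL22,DK24}.

\begin{definition}[Recursive Pseudo-projection]
A \emph{recursive pseudo-projection} (RPP) of order $m$ is a sequence of matrices $\phi_t:\R^{K_{t-1}}\otimes\R^d\to\R^{K_t}$, $1\le t\le m$, with orthonormal rows, where $K_0=1$. Its \emph{size} is $\max_tK_t$. It defines
\[
\Phi_0=1,\qquad\Psi_t=\Phi_{t-1}\otimes I_d,\qquad\Phi_t=\phi_t\Psi_t .
\]
We write $U_t\subseteq(\R^d)^{\otimes t}$ for the row space of $\Phi_t$ and $P_t=\Phi_t^\top\Phi_t$ for the projection onto it. The \emph{residual} of a vector $v$ at step $t$ is $e_t(v)=(I-\phi_t^\top\phi_t)\Psi_tv^{\otimes t}$.
\end{definition}

The maps $\Phi_t$ and $\Psi_t$ can be applied to a product of vectors in polynomial time, one factor at a time. The map $\Psi_t\otimes\Psi_t$ is itself given by an RPP of order $2t$ and polynomial size.

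\begin{definition}[Estimator]
A \emph{$V$-bounded estimator} of a tensor $M$ is a random tensor $S$ with $\E S=M$ and $\mathbf{Var}\langle T,S\rangle\le V\|T\|^2$ for all $T$, such that the image of $S$ under any given RPP can be sampled in polynomial time.
\end{definition}

The polynomial-size sequential tensor computations of~\cite[Section 3.2]{DK24} meet the last condition. The estimators we use are real parts of products of complex vectors, which plainly do.

\begin{theorem}[Main Result]\label{thm:main}
Let $Q$ be a nonnegative measure on $\R^d$ with $\int\max(1,\|v\|)^{2m}dQ\le W$, where $W\ge1$. Suppose we have $V$-bounded estimators of $M_t=\int v^{\otimes t}dQ$ for $t=2,4,\dots,2m$. Let $\delta,\tau\in(0,1)$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item In time $\poly(d,m,V,W,1/\delta,1/\tau)$ we can compute an RPP of order $m$ and size at most $3mW/\delta^2$ with the following property. With probability $1-\tau$, for all $t\le m$ and all $h\in L^2(Q)$ that vanish outside the unit ball,
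\begin{equation}\label{eq:main}
\dist\Big(\int h(v)\,v^{\otimes t}\,dQ(v),\ U_t\Big)\le\delta\,\|h\|_{L^2(Q)} .
\end{equation}
In particular, $\dist(v^{\otimes t},U_t)\le\delta/\sqrt{Q(\{v\})}$ for every atom $v$ in the unit ball.
\item Fix $\gamma\in(0,1/2]$ and suppose that $W\le e^m$. In time $\poly(d,V,1/\tau)\,e^{O_\gamma(m)}$ we can compute a list that, with probability $1-\tau$, has a point within $2\gamma$ of every atom in the unit ball of mass at least $e^{-2m}$.
\end{enumerate}
\end{theorem}

\paragraph{Discussion}
Let $Q$ be a probability measure on the unit ball, and let $S_m$ estimate $M_m$. Taking $h=1$ shows that $M_m$ is within $\delta$ of $U_m$. The average $a$ of $K_mV/(\tau\delta^2)$ copies of $\Phi_mS_m$ therefore satisfies $\|\Phi_m^\top a-M_m\|\le2\delta$, except with a further probability $\tau$. This is Theorem~\ref{thm:main-inf}(a). A query $\langle T,M_m\rangle$ is answered by $\langle\Phi_mT,a\rangle$. If $T$ is random with second moment at most $V$ in every direction, as in~\cite{DK24}, the mean squared error is at most $4V\delta^2$.

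\subsection{Compression without a Rank Bound}

We start with the usual error identity for tensor trains (compare~\cite{Ose11}).

\begin{lemma}\label{lem:telescope}
For every RPP and every finite signed measure $\nu$ on the unit ball,
\[
\Big\|(I-P_t)\int v^{\otimes t}d\nu\Big\|^2=\sum_{r=1}^t\Big\|\int e_r(v)\otimes v^{\otimes(t-r)}d\nu\Big\|^2 .
\]
In particular, $\dist(v^{\otimes t},U_t)^2\le\sum_{r\le t}\|e_r(v)\|^2$ whenever $\|v\|\le1$.
\end{lemma}
\begin{proof}
As $r$ goes from $0$ to $t$, the projections $P_r\otimes I_d^{\otimes(t-r)}$ decrease from $I$ to $P_t$. Their consecutive differences are thus mutually orthogonal projections with sum $I-P_t$. The $r$-th difference maps $v^{\otimes t}$ to $(\Psi_r^\top e_r(v))\otimes v^{\otimes(t-r)}$, and $\Psi_r^\top$ is an isometry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\eta=\delta^2/(3m)$ and $K=W/\eta$. Given $\phi_1,\dots,\phi_{t-1}$, consider
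\[
A_t=(\Psi_t\otimes\Psi_t)M_{2t}=\int(\Psi_tv^{\otimes t})(\Psi_tv^{\otimes t})^\top dQ .
\]
This is a positive semidefinite matrix with at most $Kd$ rows and trace at most $W$. Average $\lceil(Kd)^2Vm/(\tau\eta^2)\rceil$ copies of its estimator and symmetrize. By Markov's inequality, the result $\hat A_t$ is within $\eta$ of $A_t$ in Frobenius norm with probability $1-\tau/m$. Let the rows of $\phi_t$ be the eigenvectors of $\hat A_t$ with eigenvalue above $2\eta$. By Weyl's inequality there are at most $W/\eta$ of them. On their orthogonal complement the quadratic form of $A_t$ is at most $3\eta$, that is,
\[
\int e_t(v)e_t(v)^\top dQ\preceq3\eta I .
\]
By Cauchy--Schwarz, $\|\int a(v)e_t(v)\,dQ\|^2\le3\eta\int a^2dQ$ for every scalar function $a$. Apply this at step $r$ to each entry of $h(v)v^{\otimes(t-r)}$, and sum over the entries:
\[
\Big\|\int h(v)\,e_r(v)\otimes v^{\otimes(t-r)}dQ\Big\|^2\le3\eta\int h(v)^2\|v\|^{2(t-r)}dQ\le3\eta\|h\|^2_{L^2(Q)} .
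\]
Lemma~\ref{lem:telescope} now gives~\eqref{eq:main}. For an atom, take $h$ to be its indicator.
\end{proof}

\subsection{Decoding Algorithm and Analysis}

\begin{center}
\fbox{\parbox{0.94\textwidth}{
{\bf Algorithm} {\tt Decode}

{\bf Input:} An RPP of order $m$ and size at most $K$, and $\gamma\in(0,1/2]$.\\
{\bf Output:} A random point of $\R^d$.
\begin{enumerate}[leftmargin=*,nosep]
\item Set $\kappa=(2K)^{1/m}$, $q=\lceil8\kappa\log(1/\gamma)\rceil$ and $E=\{0\}$.
\item Repeat $q$ times:
\begin{enumerate}[nosep]
\item Let $\Pi$ be the projection onto $E^\perp$. Draw a standard Gaussian element $T$ of the subspace $U'=\Pi^{\otimes m}U_m$.
\item Draw $j\in\{1,\dots,m\}$ uniformly, and independent $g_l\sim N(0,I_d)$ for $l\ne j$.
\item Contract factor $l$ of $T$ with $g_l$ for every $l\neq j$, obtaining $y\in\R^d$. Replace $E$ by $E+\R y$.
\end{enumerate}
\item Return a uniformly random point of the ball of radius $2$ in $E$.
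\end{enumerate}}}
\end{center}

\begin{proposition}[Decoding a Subspace]\label{prop:decode}
{\tt Decode} runs in time $\poly(d,m,K,\log(1/\gamma))$. If $\|v\|\le1$ and $\dist(v^{\otimes m},U_m)\le\gamma^m/2$, then its output is within $2\gamma$ of $v$ with probability at least $\gamma^{O(\kappa^2m+\kappa\log(1/\gamma))}$. For constant $\gamma$ and $K=e^{O(m)}$, this is $e^{-O(m)}$.
\end{proposition}
\begin{proof}
For the running time, the matrix $\Gamma_m=\Phi_m\Pi^{\otimes m}\Phi_m^\top$ is computed by $\Gamma_0=1$ and $\Gamma_t=\phi_t(\Gamma_{t-1}\otimes\Pi)\phi_t^\top$. We may take $T=\Pi^{\otimes m}\Phi_m^\top(\Gamma_m^+)^{1/2}\xi$, where $\xi$ is a standard Gaussian vector and $\Gamma_m^+$ is the pseudoinverse. Each coordinate of $y$ then requires one application of $\Phi_m$ to a product of vectors.

Consider an iteration in which $\|\Pi v\|>\gamma$, and let $u=\Pi v/\|\Pi v\|$.

\begin{claim}\label{clm:weak}
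The event $\mathcal E=\{(u\cdot y)^2>\|y\|^2/(4\kappa)\}$ has probability at least $e^{-O(\kappa m)}$.
\end{claim}
\begin{proof}
Let $P'$ be the projection onto $U'$. Since $\Pi^{\otimes m}$ is a contraction, $u^{\otimes m}$ is within $1/2$ of $U'$, so $\|P'u^{\otimes m}\|^2\ge3/4$. Put $\Sigma=I+2\kappa uu^\top$ and
\[
a_j=\tr\big(P'(\Sigma^{\otimes j}\otimes I^{\otimes(m-j)})\big) .
\]
Then $1\le a_0\le K$ and $a_m\ge\frac34(1+2\kappa)^m\ge2^mK$. So $a_j\ge2a_{j-1}$ for some $j$. The algorithm picks this $j$ with probability $1/m$.

For this $j$, let $\tilde\Pr$ and $\tilde\E$ refer to the experiment in which $g_1,\dots,g_{j-1}$ are shifted by $\sqrt{2\kappa}\,u$, so that each has second moment matrix $\Sigma$. As $\E[TT^\top]=P'$, we have $\tilde\E\|y\|^2=a_{j-1}$ and $\tilde\E[y^\top\Sigma y]=a_j$. Subtracting gives $\tilde\E(u\cdot y)^2\ge a_{j-1}/(2\kappa)$.

The coordinates of $y$ are polynomials of degree at most $m$ in Gaussian variables. By hypercontractivity and Minkowski's inequality, $(\tilde\E\|y\|^4)^{1/2}\le3^ma_{j-1}$. Hence
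\[
\frac{a_{j-1}}{4\kappa}\le\tilde\E\Big[(u\cdot y)^2-\frac{\|y\|^2}{4\kappa}\Big]\le\tilde\E\big[\|y\|^2\mathbf 1_{\mathcal E}\big]\le3^ma_{j-1}\,\tilde\Pr[\mathcal E]^{1/2} .
\]
Thus $\tilde\Pr[\mathcal E]\ge9^{-m}/(16\kappa^2)$. Finally, Fact~\ref{fact:gauss}(iv) gives $\tilde\Pr[\mathcal E]\le e^{\kappa m}\,\Pr[\mathcal E\mid j]^{1/2}$.
\end{proof}

The vector $y$ lies in $E^\perp$. On $\mathcal E$, adding it to $E$ multiplies $\|\Pi v\|^2$ by at most $1-1/(4\kappa)$, and no iteration increases $\|\Pi v\|$. So with probability at least $e^{-O(\kappa mq)}$ we end with $\dist(v,E)\le\gamma$. As $\dim E\le q$, the output then lies within $\gamma$ of the projection of $v$ onto $E$ with probability at least $(\gamma/2)^q$.
\end{proof}

The bound $e^{-O(m)}$ is best possible for small constant $\gamma$. Indeed, the $m$-th tensor powers of all points of an $m$-dimensional ball span a space of dimension at most $4^m$.

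\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Apply part (a) with $\delta=\gamma^me^{-m}/2$ and failure probability $\tau/2$. The RPP has size $e^{O_\gamma(m)}$, and each of the at most $e^{3m}$ atoms in question satisfies the hypothesis of Proposition~\ref{prop:decode}. Output the results of $e^{O_\gamma(m)}\log(2/\tau)$ independent runs of {\tt Decode}.
\end{proof}

\section{Learning Theory Applications}\label{sec:apps}

Section~\ref{ssec:tech} reduces density estimation to finding suitable spaces of polynomials. Sections~\ref{ssec:gmm} and~\ref{ssec:mlr} find these spaces for the two models.

\subsection{Technical Machinery}\label{ssec:tech}

We first turn an RPP into explicit polynomials.

\begin{lemma}[Hermite Features]\label{lem:features}
Given an RPP of order $m$ and size $K$, we can construct polynomial maps $f_t:\R^d\to\R^{K_t}$ of degree at most $t$, $0\le t\le m$, that can be evaluated in time $\poly(d,K,2^m)$. With probability $1-e^{-m}$, for all $t\le m$ and all tensors $T$ of order $t$,
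\[
\big\|\langle\Phi_tT,f_t\rangle-\langle T,H_t\rangle\big\|_{L^2(N(0,I))}\le\dist(T,U_t)+e^{-2m}\|T\| .
\]
\end{lemma}
\begin{proof}
Draw $z_1,\dots,z_n\sim N(0,I)$ once, and let $f_t(x)$ be the average of $\re\,\Phi_t(x+\ii z_l)^{\otimes t}/\sqrt{t!}$. By Fact~\ref{fact:gauss}(ii), the expectation of $\|f_t(x)-\Phi_tH_t(x)\|^2$ over $x$ and the $z_l$ is at most $2^tK/n$. For $n=Ke^{O(m)}$, Markov's inequality shows that with the stated probability its expectation over $x$ is at most $e^{-4m}$ for all $t$. Since $\langle\Phi_tT,\Phi_tH_t\rangle=\langle P_tT,H_t\rangle$, Fact~\ref{fact:gauss}(i) completes the proof.
\end{proof}

\begin{definition}[Dictionary]
A \emph{dictionary} of degree $m$ consists of nondegenerate Gaussian densities $G_1,\dots,G_J$ and, for each $a\le J$, a space $\mathcal V_a$ of polynomials of degree at most $m$ that contains the constants. Each space is given by evaluation circuits for a spanning set. The dictionary \emph{$\eps$-captures} a density $p$ if $\|q-\sqrt{p/G_a}\|_{L^2(G_a)}\le\eps$ for some $a$ and some $q\in\mathcal V_a$.
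\end{definition}

The next lemma combines the positive semidefinite models of~\cite{MBR20} with the known robustness of maximum likelihood over convex classes (see~\cite{BB18}). Its point is that the error caused by uncaptured components does not grow with the dictionary.

\begin{lemma}[Fitting a Mixture]\label{lem:fit}
Let $F$ be a mixture whose $\eps$-captured components have total weight at least $1-\eps$. With samples and time polynomial in $2^m$, $1/\eps$ and the description length of the dictionary, we can output a sampler that is $O(\sqrt\eps)$-close to $F$ in total variation with probability $0.99$.
\end{lemma}
\begin{proof}
Let $D=\sum_a\dim\mathcal V_a$. In an orthonormal basis of $\mathcal V_a\subset L^2(G_a)$, each entry of the empirical Gram matrix of $n$ draws from $G_a$ has variance at most $9^m/n$, by hypercontractivity. So for $n=\poly(D,2^m,1/\eps)$, orthonormalizing with respect to the empirical inner product gives bases $\mathbf q_a$ whose true Gram matrices have all eigenvalues in $[1-\eps,1+\eps]$.

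Let $\mathcal A$ be the convex set of block-diagonal matrices $A=(A_a)$ with $\tr A=1$ and $A\succeq(\eps/D)I$. For $A\in\mathcal A$ put
\[
p_A(x)=\sum_aG_a(x)\,\mathbf q_a(x)^\top A_a\mathbf q_a(x) .
\]
Then $p_A>0$ and $|\int p_A-1|\le\eps$. By Cauchy--Schwarz, a captured component is $O(\eps)$-close in $L^1$ to $G_a\,(c\cdot\mathbf q_a)^2$ for some $a$ and some unit vector $c$. Averaging the matrices $cc^\top$ and mixing in $I/D$ with weight $\eps$, we get $A^*\in\mathcal A$ such that $p^*=p_{A^*}$ satisfies $\|p^*-F\|_1=O(\eps)$.

Draw $x_1,\dots,x_n\sim F$. The function $A\mapsto\frac1n\sum_l\log p_A(x_l)$ is concave, and its gradient has Frobenius norm at most $D/\eps$ on $\mathcal A$. Projected gradient ascent therefore finds an $\eps$-approximate maximizer $\hat A$ in $\poly(D/\eps)$ steps. Let $p=p_{\hat A}$ and $r=(p^*-p)/(p^*+p)$. Since $(A^*+\hat A)/2\in\mathcal A$ and $\log s\ge1-1/s$,
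\[
\eps\ge\frac1n\sum_l\log\frac{p^*(x_l)+p(x_l)}{2p(x_l)}\ge\frac1n\sum_lr(x_l) .
\]
As $\hat A$ varies, the sets $\{(x,s):r(x)>s\}$ are positivity sets of functions from a vector space of dimension $O(D^2)$. The possible functions $r$ thus form a VC-subgraph class of that dimension, bounded by $1$. For such a class, the expected largest deviation of an empirical mean is $O(D/\sqrt n)$~\cite[Sections 2.6 and 2.14]{VW96}. So $\E_Fr\le2\eps$ for polynomial $n$, and $\int p^*r\le O(\eps)$. Now
\[
2\int p^*r=\int\frac{(p^*-p)^2}{p^*+p}+\int(p^*-p)\ \ge\ \frac{\|p^*-p\|_1^2}{2+2\eps}-2\eps ,
\]
so $\|p-F\|_1=O(\sqrt\eps)$.

To sample, let $G=\frac1J\sum_aG_a$. By diagonalizing $\hat A$ and using convexity and hypercontractivity, $\int p^2/G=O(9^mJ)$. With $C=9^mJ/\eps$, this gives $\int(p-CG)_+\le\int p^2/(CG)=O(\eps)$. We draw $x\sim G$ and accept it with probability $\min(1,p(x)/(CG(x)))$, making at most $O(C\log(1/\eps))$ attempts.
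\end{proof}

\subsection{Learning Mixtures of Spherical Gaussians}\label{ssec:gmm}

\subsubsection{Implicit Moments of a Single Component}

The following proposition takes the place of Theorem~\ref{thm:main}(a). It makes no assumption about the other $k-1$ components.

\begin{proposition}\label{prop:local}
Let $F$ be a $k$-mixture of spherical Gaussians on $\R^d$, and let $m\ge\log(dk)$ be a sufficiently large integer. There is an algorithm that uses $e^{O(m)}$ samples and time and outputs an RPP of order $m$ and size $e^{O(m)}$ with the following property. If $F$ has a component $N(\mu,I)$ of weight at least $e^{-m}$ with $\|\mu\|\le\sqrt m$, then with probability $1-e^{-m}$ the vector $v=\mu/\sqrt m$ satisfies $\dist(v^{\otimes t},U_t)\le e^{-4m}$ for all $t\le m$.
\end{proposition}

\begin{proof}
We call $N(\mu,I)$ the target. A subscript $*$ or $j$ on $\Pr$ or $\E$ means conditioning on the target or on component $j$. Set
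\[
V=20^m,\qquad\delta=\frac{e^{-4m}}{2m},\qquad\Lambda=\frac{4V^2}{\delta^2},\qquad\eta=\frac{\delta^2e^{-m}}7,\qquad n=\lceil e^{Bm}\rceil,\qquad\theta=C_1\sqrt{\frac{Bm}d} .
\]
Here $C_1$ is a large absolute constant, and $B\ge6$ is a constant chosen afterwards, in Step 1. The first four parameters do not depend on $B$.

If $\theta>1/4$, then $d=O(m)$. In this case let the rows of $\phi_t$ be an orthonormal basis of the span of $\{\Psi_tu^{\otimes t}:u\in\R^d\}$. The span has dimension at most $\binom{d+m}m=e^{O(m)}$, and that many Gaussian vectors $u$ generate it almost surely. All residuals vanish, and we are done. So assume $\theta\le1/4$, which implies $d\ge m$.

\medskip\noindent\emph{Step 1: The size of the RPP.}
Let $s\ge0$ be the largest integer with $\theta^s\ge\eta/\Lambda$, and put $K=k\binom{d+s}s$. Since $\theta\le1/4$, we have $s\le C_2m$ for an absolute constant $C_2$. If $s=0$, then $K=k$. Otherwise
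\[
K\le k\,\theta^{-2s}\Big(\frac{e\theta^2(d+s)}s\Big)^s\le k\Big(\frac\Lambda\eta\Big)^2e^s\Big(1+\frac{C_1^2Bm}s\Big)^s .
\]
The last expression increases with $s$. So in both cases $K\le e^{C_3m\log B}$, with $C_3$ independent of $B$. As $\sqrt n\ge e^{Bm/2}$, we can fix $B$ so large that
\begin{equation}\label{eq:B}
n^{-1/2}\le\min\Big(\frac V\Lambda,\ \frac\eta{Kd\Lambda}\Big).
\end{equation}

\noindent\emph{Step 2: Two views, and a filter on variances.}
Given $x\sim F$, draw $z\sim N(0,I)$ and put $X=x+\sqrt{1-\theta}\,z$ and $X'=x-\sqrt{1-\theta}\,z$. Under component $j$, both views are $N(\mu_j,\nu_jI)$ with $\nu_j=\sigma_j^2+1-\theta$, and their coordinatewise correlation is $\varrho_j=(\sigma_j^2-1+\theta)/\nu_j$. For the target the variance is $\nu=2-\theta$. Call $j$ \emph{regular} if $|\nu_j-\nu|\le\theta$. Regular components, among them the target, have $0\le\varrho_j\le\theta$.

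Draw independent copies $Z_1,\dots,Z_n$ of $X$, and define
\[
\mathcal S=\big\{u:|\|u\|^2-\nu d|\le\theta d/8\big\},\qquad\cG=\big\{u\in\mathcal S:u\cdot Z_l\le\theta d/2\text{ for all }Z_l\in\mathcal S\big\}.
\]

\begin{claim}\label{clm:filter}
With probability $1-3kn^{-1/2}$ over the $Z_l$, both $\Pr_*[X\notin\cG]$ and $\sum_{j\text{ irregular}}w_j\Pr_j[X\in\cG]$ are at most $n^{-1/2}$.
\end{claim}
\begin{proof}
Call an event \emph{rare} if its probability is $O(e^{-c\theta^2d})$ for an absolute constant $c>0$. For large $C_1$, each rare event below has probability at most $n^{-3}$. We also have $\theta d\ge C_1\sqrt{md}\ge C_1m$.

Under the target, $X=\mu+\sqrt\nu g$ with $g$ standard Gaussian. Leaving $\mathcal S$ is rare, because $\|\mu\|^2\le\theta d/32$, the variable $\mu\cdot g$ has variance at most $d$, and $\|g\|^2$ concentrates. For a fixed $Z_l\in\mathcal S$, the product $X\cdot Z_l$ is Gaussian with mean at most $\sqrt{3md}\le\theta d/4$ and variance at most $6d$. Exceeding $\theta d/2$ is therefore rare. So $\Pr_*[X\notin\cG]\le1/n$.

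If $\nu_j>\nu+\theta$, then $X\in\mathcal S$ is rare under $j$. Indeed, the mass of the ball $\{\|u\|^2\le(\nu+\theta/8)d\}$ is largest when $\mu_j=0$, and then Fact~\ref{fact:gauss}(vi) applies.

Suppose that $\nu_j<\nu-\theta$. For independent $X,Z$ from component $j$, the event $\|X-Z\|^2>(2\nu-3\theta/2)d$ is rare. Outside this event, $X,Z\in\mathcal S$ implies $2X\cdot Z\ge5\theta d/4$. So a point $X$ from component $j$ lies in $\cG$ only if one of at most $n$ rare events occurs, or if $X\in\mathcal S$ and no $Z_l$ both comes from $j$ and lies in $\mathcal S$. With $p_j=w_j\Pr_j[X\in\mathcal S]$, the expectation of $w_j\Pr_j[X\in\cG]$ is at most $n^{-2}+p_j(1-p_j)^n\le2/n$. Markov's inequality gives the claim.
\end{proof}

Fix $\cG$ as in the claim. Steps 3 and 4 construct $\phi_t$ from $\Psi_t$, which has $D\le Kd$ rows.

\medskip\noindent\emph{Step 3: Bounding second moments.}
With an independent $Y\sim N(0,I)$, let
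\[
\chi(X,Y)=m^{-t/2}\,\re\,\Psi_t(X+\ii\sqrt\nu\,Y)^{\otimes t}\in\R^D .
\]
By Fact~\ref{fact:gauss}(ii), $\E_*\chi=\Psi_tv^{\otimes t}$. If $\mu$ were $0$, the same fact would bound the second moment of $\chi$ in any unit direction by $(2\nu)^tt!/m^t\le4^m$. Parts (iii) and (iv) then give $\E_*[\chi\chi^\top]\preceq e^{m/2}3^m4^mI\preceq VI$.

Other components may make $\chi$ large, so we damp it by the weight
\[
g(X,Y)=\mathbf 1\{X\in\cG\}\cdot\mathbf 1\{\|\chi\|^2\le D\Lambda\}\cdot\exp(-\chi^\top L\chi),
\]
where $L$ starts at $0$. Estimate $\E[g\chi\chi^\top]$ to operator error $\Lambda$. If the estimate has a unit eigenvector $h$ with eigenvalue above $2\Lambda$, add $hh^\top/(D\Lambda)$ to $L$ and repeat.

Since $1-e^{-a}\ge a/2$ on $[0,1]$, each update lowers $\E g$ by at least $\E[g\,(h\cdot\chi)^2]/(2D\Lambda)\ge1/(2D)$. Hence there are at most $2D$ updates, and $\tr L\le2/\Lambda$. At the end, $f=g\chi$ satisfies
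\begin{equation}\label{eq:f}
\|f\|^2\le D\Lambda,\qquad\E[ff^\top]\preceq3\Lambda I,\qquad\|\E_*f-\Psi_tv^{\otimes t}\|\le\delta .
\end{equation}
For the last bound, note that $\E_*[1-g]\le n^{-1/2}+V/\Lambda+V\tr L\le4V/\Lambda$. By Cauchy--Schwarz, the bias in any unit direction is at most $\sqrt{V\cdot4V/\Lambda}=\delta$.

\medskip\noindent\emph{Step 4: The spectral step.}
Let $Y'$ be an independent copy of $Y$, and let $A=\E[f(X,Y)f(X',Y')^\top]$. Compute a symmetric estimate $\hat A$ with operator error $\eta$. Let the rows of $\phi_t$ be eigenvectors for its $\min(K,D)$ largest eigenvalues. If $D\le K$ the residual vanishes, so assume $D>K$.

Let $A_{\rm reg}$ be the contribution of the regular components to $A$. Claim~\ref{clm:filter}, \eqref{eq:B} and~\eqref{eq:f} give $\|A-A_{\rm reg}\|_{\rm op}\le D\Lambda n^{-1/2}\le\eta$. Let $c_{j,\alpha}$ be the Hermite coefficients of $X\mapsto\E_Yf(X,Y)$ with respect to $N(\mu_j,\nu_jI)$. Mehler's formula, together with Parseval's identity, Jensen's inequality and~\eqref{eq:f}, gives
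\[
A_{\rm reg}=\sum_{j\text{ regular}}w_j\sum_\alpha\varrho_j^{|\alpha|}c_{j,\alpha}c_{j,\alpha}^\top,\qquad\sum_jw_j\sum_\alpha c_{j,\alpha}c_{j,\alpha}^\top\preceq3\Lambda I .
\]
All terms are positive semidefinite, because $\varrho_j\ge0$. At most $K$ of them have $|\alpha|\le s$. The others sum to a matrix of norm at most $3\Lambda\theta^{s+1}\le3\eta$. So the $(K+1)$-st eigenvalue of $A_{\rm reg}$ is at most $3\eta$, and that of $\hat A$ is at most $5\eta$.

Let $h$ be a unit vector orthogonal to the rows of $\phi_t$. Keeping only the target's term with $\alpha=0$, we obtain
\[
e^{-m}(h\cdot\E_*f)^2\le h^\top A_{\rm reg}h\le7\eta=e^{-m}\delta^2 .
\]
With~\eqref{eq:f}, this gives $\|e_t(v)\|\le2\delta$. Lemma~\ref{lem:telescope} then yields $\dist(v^{\otimes t},U_t)\le e^{-4m}$.

We estimated $e^{O(m)}$ means of variables bounded by $e^{O(m)}$, each to accuracy $e^{-O(m)}$. By Hoeffding's inequality, $e^{O(m)}$ samples make the total failure probability, including that of Claim~\ref{clm:filter}, at most $e^{-m}$.
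\end{proof}

\subsubsection{Density Estimation}

We shorten lists with a variant of the reduction in~\cite{DKS18}.

\begin{lemma}[Pruning]\label{lem:prune-gmm}
Given a finite set $\cL\subset\R^d$, $w>0$, $\rho\ge8\sqrt{\log(64/w^2)}$ and samples from $F$, we can find a subset of $\cL$ of size at most $3/w$ in time $\poly(d,|\cL|,1/w,m)$ with the following property. Suppose $F$ has a component $N(\mu,\sigma^2I)$ of weight at least $w$, with $\sigma^2\le2$ and $\dist(\mu,\cL)\le\rho/4$. Then with probability $1-e^{-m}$ the subset has a point within $5\rho/4$ of $\mu$.
\end{lemma}
\begin{proof}
Draw samples $x_1,\dots,x_N$. Call $b\in\cL$ \emph{feasible} if there is $g^b\in[0,1]^N$ with $\sum_lg^b_l=wN/2$ such that, for every $b'\in\cL$ with $\|b-b'\|\ge\rho$,
\[
\sum_lg_l^b\,\mathbf 1\{\|x_l-b'\|\le\|x_l-b\|\}\le w^2N/32 .
\]
This is a linear program. Output a maximal set of feasible points with pairwise distances at least $\rho$.

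Two output points satisfy $g^b\cdot g^{b'}\le w^2N/16$. If there are $q$ of them, Cauchy--Schwarz gives $(qw/2)^2\le\frac1N\|\sum_bg^b\|^2\le qw/2+q^2w^2/16$. Hence $q\le3/w$.

Let $\|b-\mu\|\le\rho/4$ and $\|b-b'\|\ge\rho$. A sample from the component is at least as close to $b'$ as to $b$ with probability at most $e^{-\rho^2/64}\le w^2/64$. For polynomial $N$, Hoeffding's inequality shows that a multiple of the indicator of the component's samples makes $b$ feasible. By maximality, some output point is within $\rho$ of $b$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:gmm}}
Let $\eps_0=c\eps^2$, $w=\eps_0/k$ and $m=\lceil C\log(dk/\eps)\rceil$, with $c$ small and then $C$ large. Call a component \emph{heavy} if its weight is at least $w$. By Lemma~\ref{lem:fit}, it suffices to build, in time $e^{O(m)}$, a dictionary of degree $m$ that $\eps_0$-captures every heavy component.

\emph{Guessing the scale.} Let $N_0=e^{O(m)}$ bound the sample size of Proposition~\ref{prop:local}, and put $\zeta=e^{-m}/(N_0d)$. Draw $O(m/w^2)$ pairs of samples and record the absolute differences of their first coordinates. For heavy $i$, one of these lies in $[\sigma_i,2\sigma_i]$ with probability $1-e^{-m}$. Multiplying them by a fine grid in $[1/2,1]$ gives $e^{O(m)}$ values $s$, one of which satisfies $|\sigma_i/s-1|\le\zeta$.

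We run the rest of the algorithm for every $s$, on the samples divided by $s$. For the analysis, fix a heavy component and a correct $s$ for it, and let $\mu$ be its rescaled mean. By Fact~\ref{fact:gauss}(vi), setting its rescaled variance to exactly $1$ changes the law of $N_0$ samples by $O(e^{-m})$. So Proposition~\ref{prop:local} applies to it, with failure probability $O(e^{-m})$.

\emph{Locating the mean.} The first $j$ coordinates of a sample follow a spherical mixture on $\R^j$. Let $\mu_{\le j}$ be the corresponding part of $\mu$. We construct lists $\cL_j\subset\R^j$ with
\[
|\cL_j|\le3/w\qquad\text{and}\qquad\dist(\mu_{\le j},\cL_j)\le\sqrt m/2,
\]
starting from the single point of $\R^0$.

Given $\cL_{j-1}$, extend each of its points by the $j$-th coordinate of each of $O(m/w)$ fresh samples. With probability $1-e^{-m}$, some extension $b$ is within $\sqrt m/2+1\le\sqrt m$ of $\mu_{\le j}$. For every extension $b$, apply Proposition~\ref{prop:local} in $\R^j$ to the samples translated by $-b$. Run {\tt Decode} $e^{O(m)}$ times on the result with $\gamma=1/32$, and map each output $y$ to $b+\sqrt m\,y$. Since $e^{-4m}\le\gamma^m/2$, with probability $1-O(e^{-m})$ one of these points is within $\sqrt m/16$ of $\mu_{\le j}$. Applying Lemma~\ref{lem:prune-gmm} to all of them, with $\rho=\sqrt m/4$, gives $\cL_j$.

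\emph{Building the dictionary.} For each $b\in\cL_d$, apply Proposition~\ref{prop:local} once more around $b$, and then Lemma~\ref{lem:features}. Add to the dictionary (in the rescaled coordinates) the Gaussian $G=N(b,I)$, with the span of the coordinates of the maps $f_t(x-b)$.

Suppose that $a=\mu-b$ has $\|a\|\le\sqrt m/2$. The Hermite generating function gives
\[
\sqrt{\frac{N(\mu,I)}{G}(x)}=\sum_{t\ge0}\langle T_t,H_t(x-b)\rangle,\qquad T_t=e^{-\|a\|^2/8}\frac{(a/2)^{\otimes t}}{\sqrt{t!}} .
\]
The numbers $\|T_t\|^2$ are Poisson probabilities with mean $\|a\|^2/4\le m/16$, so $\sum_{t>m}\|T_t\|^2\le(e/16)^m$. For $t\le m$,
\[
\dist(T_t,U_t)\le e^{-4m}\sqrt{(m/4)^t/t!}\le e^{-3m}.
\]
By Lemma~\ref{lem:features}, the dictionary $e^{-\Omega(m)}$-captures $N(\mu,I)$. It also $e^{-\Omega(m)}$-captures the true component, by Fact~\ref{fact:gauss}(vi) and the inequality $\int(\sqrt p-\sqrt{p'})^2\le2\dtv(p,p')$. For large $C$, this error is at most $\eps_0$.

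The size and time bounds hold for every $s$, correct or not. Correctness requires $O(dk)$ events, each of which fails with probability $O(e^{-m})$. \qed

\subsection{Learning Mixtures of Linear Regressions}\label{ssec:mlr}

\paragraph{Problem Setup}
Let $F$ and $\pi$ be as in Theorem~\ref{thm:mlr-par}. Call an atom $(\beta_*,\sigma_*)$ of $\pi$ \emph{heavy} if its mass is at least $w$. Let $m\ge C\log(d/w)$ be an integer, where $C$ is a large constant. All procedures below take time $e^{O(m)}$. For $b\in\R^d$, define
\[
\rho(b)=\sqrt{\|\beta-b\|^2+\sigma^2},
\]
which is a random variable under $\pi$, and let $\rho_*(b)$ be its value at the atom under discussion. The function $\rho$ is $1$-Lipschitz in $b$. Given $(\beta,\sigma)$, the residual $y-b\cdot x$ has law $N(0,\rho(b)^2)$.

For $\Delta>0$, let $Q_{b,\Delta}$ be the measure on $\R^d$ given by
\[
\int f\,dQ_{b,\Delta}=\E_\pi\Big[e^{-m\rho(b)^2/(2\Delta^2)}f\big((\beta-b)/\Delta\big)\Big].
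\]

\begin{lemma}[Localized Moments]\label{lem:fourier}
Let $\omega=\sqrt m/\Delta$, $(x,y)\sim F$, and let $z\sim N(0,I)$ be independent. For $0\le t\le2m$,
\[
S_t=m^{-t/2}\,\re\big[e^{\ii\omega(y-b\cdot x)}(z-\ii x)^{\otimes t}\big]
\]
is a $16^m$-bounded estimator of $\int v^{\otimes t}dQ_{b,\Delta}$. The measure $Q_{b,\Delta}$ satisfies the hypothesis of Theorem~\ref{thm:main} with $W=1$. If a heavy atom has $\rho_*(b)\le\Delta$, then $(\beta_*-b)/\Delta$ lies in the unit ball and has $Q_{b,\Delta}$-mass at least $e^{-3m/2}$.
\end{lemma}
\begin{proof}
Condition on $(\beta,\sigma)$ and put $a=\beta-b$. For $\lambda\in\R^d$,
\[
\E\big[e^{\ii\omega(y-b\cdot x)}e^{\lambda\cdot(z-\ii x)}\big]=e^{-\omega^2\sigma^2/2}\,e^{\|\lambda\|^2/2}\,e^{-\|\omega a-\lambda\|^2/2}=e^{-\omega^2\rho(b)^2/2}\,e^{\omega\lambda\cdot a}.
\]
Comparing the terms of degree $t$ in $\lambda$ gives the mean of $S_t$. The phase has modulus one and $x$ is standard Gaussian, so Fact~\ref{fact:gauss}(ii) bounds the second moment in a unit direction by $2^tt!/m^t\le16^m$. We may take $W=1$ because $r^2e^{-r^2/2}\le1$ for all $r$. The mass of the atom is at least $we^{-m/2}$.
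\end{proof}

\subsubsection{Parameter Estimation}

The algorithm has four subroutines. Let $n=\lceil100d/w\rceil$, $\zeta=1/(100n)$ and $\Lambda=10^6n^2$. Each guarantee below concerns a fixed heavy atom and fails with probability $O(e^{-m})$.

\medskip\noindent{\tt Scales}$(b)$ returns the values $|y-b\cdot x|$ for $O(m/w)$ fresh samples. One of them is \emph{correct}, meaning that it lies in $[\rho_*(b),2\rho_*(b)]$.

\medskip\noindent{\tt Refine}$(b,\Delta)$ applies Theorem~\ref{thm:main}(b) to $Q_{b,\Delta}$ with $\gamma=1/144$, and maps each output $v$ to $b+\Delta v$. If $\Delta>0$ is correct, some resulting point is within $\Delta/72\le\rho_*(b)/36$ of $\beta_*$.

\medskip\noindent{\tt Jump}$(b,\Delta)$ draws $n$ samples and takes the first $d$ with $|y-b\cdot x|\le\sqrt\Lambda\,\Delta$. If there are that many, it solves the $d$ equations $y=b'\cdot x$ for $b'$. It returns the solutions from $2m$ independent trials.

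\begin{lemma}\label{lem:jump}
Let $r=\rho_*(b)>0$, let $\Delta$ be correct, and let $R=\rho(\beta_*)$. Suppose that $0\le R_0\le r$ and $\pi(R_0<R\le\Lambda r)\le2\zeta$. Then {\tt Jump} returns a point $b'$ with $\rho_*(b')\le33d^2R_0$.
\end{lemma}
\begin{proof}
The atom has $R=\sigma_*\le r$ and mass greater than $2\zeta$, so $\sigma_*\le R_0$. Call a sample \emph{near} if its parameters have $R\le R_0$, and \emph{far} if they have $R>\Lambda r$. In one trial, every sample is near or far except with probability $2\zeta n=0.02$.

A near sample has $\rho(b)\le2r\le2\Delta$, so it is rejected with probability at most $4/\Lambda$. A far sample has $\rho(b)\ge\Lambda r/2$, so it is accepted with probability at most $\sqrt\Lambda\Delta/\rho(b)\le4/\sqrt\Lambda$. Thus no near sample is rejected and no far one is accepted, except with probability $0.004$. The expected wait for $d$ near samples is at most $d/w$, so the trial contains that many except with probability $0.01$.

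Consider the first $d$ near samples of an infinite sequence. Nearness is independent of $x$, so their covariates form a standard Gaussian matrix $X$. Each row of $X$ has distance distributed as $|N(0,1)|$ from the span of the others, and the reciprocals of these distances are the column norms of $X^{-1}$. Hence $\|X^{-1}\|_{\rm op}\le10d^{3/2}$ except with probability $0.1$. The vector of residuals $y-\beta_*\cdot x$ has expected squared norm at most $dR_0^2$, so its norm is at most $\sqrt{10d}\,R_0$ except with probability $0.1$. Each trial therefore gives $\|b'-\beta_*\|\le32d^2R_0$ with probability at least $1/2$.
\end{proof}

\noindent{\tt Prune}$(\mathcal C)$ considers all pairs $(b,\Delta)$ with $b\in\mathcal C$ and $\Delta\in{\tt Scales}(b)$. Let $Z(b,\Delta)=Q_{b,\Delta}(\R^d)=\E S_0$ for $\Delta>0$, and let $Z(b,0)=\Pr[y=b\cdot x]=\pi(\rho(b)=0)$. It estimates all these numbers to within $e^{-2m}$ and discards the pairs whose estimate is below $3e^{-2m}$. It scans the remaining pairs in order of increasing $\Delta$, and keeps $b$ unless a point already kept lies within $4\Delta$ of $b$.

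\begin{lemma}\label{lem:prune-mlr}
The output $\cL$ of {\tt Prune} has at most $e^{2m}$ points, and at most $k$ if $\pi$ is supported on $k$ points. Moreover, $\min_{b\in\cL}\rho_*(b)\le9\min_{b\in\mathcal C}\rho_*(b)$.
\end{lemma}
\begin{proof}
We have $Z(b,\Delta)\le\pi(\rho(b)\le2\Delta)+e^{-2m}$. So for each pair that is not discarded, the event $\{\rho(b)\le2\Delta\}$ has $\pi$-mass at least $e^{-2m}$. By the scanning rule, these events are disjoint for the kept pairs. This proves the size bounds.

Let $b$ minimize $\rho_*$ over $\mathcal C$, and let $\Delta$ be correct for it. Then $Z(b,\Delta)\ge e^{-3m/2}\ge4e^{-2m}$, so the pair is not discarded. Hence some kept point is within $4\Delta\le8\rho_*(b)$ of $b$.
\end{proof}

\begin{center}
\fbox{\parbox{0.94\textwidth}{
{\bf Algorithm} {\tt Find-Regressors}
\begin{enumerate}[leftmargin=*,nosep]
\item Set $\cL=\{0\}$.
\item Repeat $\lceil(2\log_2\Lambda+4)/\zeta\rceil$ times:
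\begin{enumerate}[nosep]
\item Let $\mathcal C$ consist of $\cL$ and the outputs of {\tt Refine}$(b,\Delta)$ and {\tt Jump}$(b,\Delta)$, for all $b\in\cL$ and all positive $\Delta\in{\tt Scales}(b)$.
\item Set $\cL={\tt Prune}(\mathcal C)$.
\end{enumerate}
\item Return $\cL$.
\end{enumerate}}}
\end{center}

\paragraph{Proof of Theorem~\ref{thm:mlr-par}}
Take $m=\lceil C\log(d/w)\rceil$. The number of rounds is a fixed polynomial in $d/w$, and there are at most $1/w$ heavy atoms. So for large $C$, all the guarantees we use hold together with probability $0.99$. The running time is $\poly(d/w)$, and Lemma~\ref{lem:prune-mlr} bounds the size of the list.

Fix a heavy atom. Let $r$ and $r'$ be the values of $\min_{b\in\cL}\rho_*(b)$ before and after a round. We prove that at the end
\begin{equation}\label{eq:36}
\min_{b\in\cL}\rho_*(b)\le36\sigma_* .
\end{equation}
If $r=0$, then $r'=0$. Otherwise {\tt Refine} and {\tt Prune} give $r'\le9\sigma_*+r/4$. Thus~\eqref{eq:36} persists once it holds, and until then $r'\le r/2$. It remains to count the rounds before it holds.

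Let $R=\rho(\beta_*)$ and $N(t)=\pi(R\le t)$. Call such a round \emph{crowded} if $\pi(r/\Lambda<R\le\Lambda r)>\zeta$. Since $r$ at least halves each time, any given value of $R$ belongs to at most $2\log_2\Lambda+1$ of these intervals. So there are at most $(2\log_2\Lambda+1)/\zeta$ crowded rounds.

In any other round, let $R_0$ be the least $t\ge0$ with $N(t)\ge N(r/\Lambda)-\zeta$. Then $R_0\le r/\Lambda$ and $\pi(R_0<R\le\Lambda r)\le2\zeta$. Lemmas~\ref{lem:jump} and~\ref{lem:prune-mlr} give $r'\le297d^2R_0$. If $R_0=0$, then~\eqref{eq:36} now holds. If $R_0>0$, then $r'/\Lambda<R_0$, so $N(r'/\Lambda)<N(r/\Lambda)-\zeta$. The quantity $N(r/\Lambda)\in[0,1]$ does not increase over the rounds we are counting. So at most $1/\zeta+1$ of them are not crowded, and the algorithm runs for long enough. \qed

\begin{corollary}[Separated Regressors]\label{cor:sep}
Let $F$ be a $k$-MLR with all $w_i\ge w$, all $\sigma_i\le\bar\sigma$, and $\|\beta_i-\beta_j\|\ge200\bar\sigma>0$ for $i\ne j$. Given $w$, $\bar\sigma$ and $\eps$, in $\poly(d,1/w,1/\eps)$ time we can output $k$ vectors that with high probability match the $\beta_i$, in some order, to within $\eps\bar\sigma$.
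\end{corollary}
\begin{proof}
By~\eqref{eq:36}, the size bound and the separation, $\cL$ consists of exactly one point $b_i$ for each $i$, and $\rho(b_i)\le\Delta:=36\bar\sigma$ at the $i$-th atom. Now take $m=\lceil C\log(d/(w\eps))\rceil$ and $Q=Q_{b_i,\Delta}$. The point $v_i=(\beta_i-b_i)/\Delta$ has mass at least $e^{-3m/2}$, and every other atom of $Q$ has norm at least $4$. The mean $\int v\,dQ/Q(\R^d)$ is therefore within $e^{3m/2}\sup_{r\ge4}(r+1)e^{-mr^2/2}\le e^{-m}$ of $v_i$. Averaging $S_1$ and $S_0$ estimates this mean to accuracy $e^{-m}$.
\end{proof}

\subsubsection{Density Estimation}

\begin{lemma}[Hermite Tail]\label{lem:tail}
Let $\Sigma$ be a $2\times2$ covariance matrix whose eigenvalues lie between two positive absolute constants. The Hermite expansion of $\psi=\sqrt{N(0,\Sigma)/N(0,I)}$ beyond total degree $m$ has $L^2(N(0,I))$ norm $O(e^{-\Omega(m)})$.
\end{lemma}
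\begin{proof}
Truncation by total degree commutes with rotations. So we may assume that $\Sigma$ is diagonal, and then $\psi$ is a product of two univariate functions. For the factor $\psi_\lambda$ with variance $\lambda$, a Gaussian integral gives
\[
\sum_tc_t\frac{z^t}{\sqrt{t!}}=\E\big[\psi_\lambda(x)e^{zx-z^2/2}\big]=c_0\,e^{sz^2/2},\qquad s=\frac{\lambda-1}{\lambda+1},
\]
where the $c_t$ are its Hermite coefficients and $c_0\le1$. Thus the odd coefficients vanish, and $|c_{2t}|\le|s|^t\sqrt{(2t)!}/(2^tt!)\le|s|^t$. Since $|s|$ is bounded away from $1$, the lemma follows.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:mlr-dens}}
Let $\eps_0=c\eps^2$, $w=\eps_0/k$ and $m=\lceil C\log(dk/\eps)\rceil$, with $c$ small and then $C$ large. Run {\tt Find-Regressors}, and fix any unit vector $u_0$. For each $b\in\cL$ and each positive $\Delta\in{\tt Scales}(b)$, put $b'=b+2\Delta u_0$ and $\Delta'=3\Delta$. (The shift keeps the regressor from being too close to the center, so that we can control its direction.) Apply Theorem~\ref{thm:main}(a) to $Q_{b',\Delta'}$ with $\delta=e^{-4m}$ and $\tau=e^{-m}$, and then apply Lemma~\ref{lem:features}.

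Let $\tilde y=(y-b'\cdot x)/\Delta'$. Add to the dictionary the Gaussian $G=L_{b',\Delta'}$, under which $(x,\tilde y)$ is standard. Its space of polynomials is spanned by the coordinates of $h_a(\tilde y)f_t(x)$ for $a+t\le m$.

Fix a heavy component $i$, a point $b$ satisfying~\eqref{eq:36} for it, and a correct $\Delta$. Then $\Delta\le72\sigma_i$, and $v=(\beta_i-b')/\Delta'$ and $\tilde\sigma=\sigma_i/\Delta'$ satisfy
\[
\|v\|\ge1/3,\qquad\tilde\sigma\ge1/216,\qquad\|v\|^2+\tilde\sigma^2\le1 .
\]
Let $u=v/\|v\|$. By Theorem~\ref{thm:main}(a) and Lemma~\ref{lem:fourier}, for all $t\le m$,
\[
\dist(u^{\otimes t},U_t)\le3^m\,e^{-4m}\,e^{3m/4}\le e^{-2m}.
\]

Under the component, $\tilde y=v\cdot x+\tilde\sigma\xi$. So its density ratio to $G$ depends only on the pair $(u\cdot x,\tilde y)$. This pair is a centered Gaussian whose covariance has determinant $\tilde\sigma^2$ and trace at most $2$. By Lemma~\ref{lem:tail}, the square root of the ratio is within $O(e^{-\Omega(m)})$ of a sum $\sum_{a+t\le m}c_{a,t}h_a(\tilde y)h_t(u\cdot x)$ with $|c_{a,t}|\le1$. By Lemma~\ref{lem:features}, replacing $h_t(u\cdot x)$ by $\langle\Phi_tu^{\otimes t},f_t(x)\rangle$ changes each term by at most $2e^{-2m}$ in $L^2(G)$.

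For large $C$, the dictionary therefore $\eps_0$-captures every heavy component. The other components have total weight at most $\eps_0$, and Lemma~\ref{lem:fit} completes the proof. \qed

\section{Conclusions}

We showed that implicit moment estimation needs no rank bound, and that its output can be decoded into approximate parameters. This led to fully polynomial-time algorithms for all mixtures of linear regressions with standard Gaussian covariates and Gaussian noise, and for all mixtures of spherical Gaussians.

The results have limitations that suggest further questions. Our exponents are very large, mostly because of the decoding step. Can they be made small? Our density estimators are improper. Can one output a mixture of few components in polynomial time? Finally, we work with exact real arithmetic and exactly Gaussian distributions. We have not analyzed bit complexity, and we do not know how far the Gaussian assumptions can be relaxed.

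\end{document}
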